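\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Mean curvature less than one in de Sitter space]
{Complete Spacelike Hypersurfaces of Constant Mean Curvature Less Than One in de Sitter Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic boundaries of complete spacelike hypersurfaces of constant mean curvature $\sigma\in[0,1)$ in de Sitter space $dS_{n+1}$, $n\ge3$. A nonempty closed set occurs for some such $\sigma$ if and only if it has at least two points and Assouad dimension less than $(n-2)/2$. For given $\sigma$ the dimension is at most $\frac n2(1-\sqrt{1-\sigma^2})-1$, and this bound is attained whenever it is a nonnegative integer. Akutagawa's theorem on Goddard's conjecture is the case in which the bound is negative. As an application we find, in every dimension at least four, maximal globally hyperbolic spatially compact de Sitter spacetimes that have no foliation by Cauchy hypersurfaces of constant mean curvature.
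\end{abstract}

\maketitle

\section{Introduction}

Let $\R^{n+1,1}$ be Minkowski space with its Lorentz product $\la\,,\ra$, and let
\[ dS_{n+1}=\{X\in\R^{n+1,1}:\la X,X\ra=1\} \]
be de Sitter space. Its future infinity is the conformal sphere $S^n$ of future null rays. Throughout, $n\ge3$ and hypersurfaces are connected.

Fix future null vectors $a,b$ with $\la a,b\ra=-1$ and identify $\{a,b\}^\perp$ with $\R^n$. We write $S^n=\R^n\cup\{\infty\}$, where $\infty$ is the ray of $a$ and $\zeta\in\R^n$ is the ray of $\xi(\zeta)=\zeta+b+\frac12|\zeta|^2a$. The map
\begin{equation}\label{model}
X(x,u)=\frac1u\Big(x+b+\frac{|x|^2-u^2}{2}\,a\Big),\qquad x\in\R^n,\ u>0,
\end{equation}
parametrizes the steady state space $\{\la X,a\ra<0\}$, with metric $u^{-2}(|dx|^2-du^2)$. This is the half space model of \cite{Mo3,SX}. The future is the direction of decreasing $u$.

We study complete spacelike immersed hypersurfaces $\Sigma$ satisfying
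\begin{equation}\label{plateau}
H=\sigma,\qquad \partial_\infty\Sigma=\Lambda .
\end{equation}
Here $H$ is the average of the principal curvatures for the future unit normal, with the sign for which the planes $u=\mathrm{const}$ have $H=1$. The asymptotic boundary $\partial_\infty\Sigma$ is the set of limit points of $\Sigma$ at infinity. After reversing time if necessary, $\sigma\ge0$.

For $\sigma>1$ this asymptotic Plateau problem was solved by Montiel \cite{Mo3} when $\Lambda$ bounds a mean convex domain, and by Spruck and Xiao \cite{SX} when it bounds any smooth bounded domain. The latter work also treats other curvature functions, by duality with hyperbolic space; see \cite{GSX,MY,W} for the hyperbolic problem. For such boundarie $\sigma>1$ is necessary.

The range $\sigma\le1$ has been studied through Goddard's conjecture \cite{Go} that complete hypersurfaces of constant mean curvature are umbilic. Montiel \cite{Mo1} proved the conjecture for compact hypersurfaces. Akutagawa \cite{Ak} proved it for
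\[ \sigma<\sigma_c:=\frac{2\sqrt{n-1}}{n}; \]
see also \cite{Ra} for surfaces. It fails for every $\sigma\in[\sigma_c,1)$ because of the graphs
\begin{equation}\label{tubes}
u=\theta\dist(x,\R^j),\qquad H=\frac1n\Big((j+1)\nu+\frac{n-j-1}{\nu}\Big),\quad \nu=\frac1{\sqrt{1-\theta^2}},
\end{equation}
which are products $\mathbb H^{j+1}\times S^{n-j-1}$ bounded by round $j$-spheres. The case $j=0$ is called the hyperbolic cylinder.

Our purpose is to find out how far the conjecture fails, by deciding which sets $\Lambda$ occur in \eqref{plateau} with $\sigma<1$. The answer is in terms of the Assouad dimension $\dim_A\Lambda$. This is the infimum of the numbers $s$ for which there is a constant $C$ such that
\begin{equation}\label{assouad}
\text{$\Lambda\cap B(x,R)$ is covered by $C(R/r)^s$ balls of radius $r$}
\end{equation}
for all $x$ and all $0<r<R$. It is M\"obius invariant and can be computed in $S^n$ or in $\R^n$ \cite{Lu}. It is at least the Hausdorff dimension, and the two agree for Ahlfors regular sets.

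When $\infty\in\Lambda$ we put
\[ E=\Lambda\cap\R^n,\qquad \Omega=\R^n\setminus E,\qquad \rho=\dist(\cdot,E). \]
Suppose that $E$ is closed of measure zero and $\Omega$ is connected. We call $u\in C^\infty(\Omega)\cap C(\R^n)$ \emph{admissible} if
\[ u>0 \text{ in }\Omega,\qquad u=0\text{ on }E,\qquad \sup_\Omega|Du|<1 . \]
Its graph is complete and has asymptotic boundary $\Lambda$. The graph has mean curvature $\sigma$ when
\begin{equation}\label{eq}
Q[u]:=\nu-\frac un\dv(\nu Du)=\sigma,\qquad \nu=\frac1{\sqrt{1-|Du|^2}} .
\end{equation}
Finally, set
\[ s(\sigma)=\frac n2\Big(1-\sqrt{1-\sigma^2}\Big)-1,\qquad \theta_n=\sqrt{1-n^{-2}} . \]

\begin{theorem}\label{thA}
Let $\Sigma$ be a complete noncompact spacelike immersed hypersurface in $dS_{n+1}$ of constant mean curvature $\sigma\in[0,1]$. Then $\Sigma$ is embedded, and $\Lambda=\partial_\infty\Sigma$ is a nonempty subset of future infinity. If any point of $\Lambda$ is placed at $\infty$, then $\Sigma$ is the graph of an admissible solution of \eqref{eq}. If $\sigma<1$, then $\Lambda$ has at least two points,
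\begin{equation}\label{height}
c\,\rho\le u\le\theta_n\rho\qquad\text{with } c=c(n,\sigma)>0,
\end{equation}
and
\begin{equation}\label{dim}
\dim_A\Lambda\le s(\sigma).
\end{equation}
\end{theorem}

Since $s(\sigma)<0$ exactly when $\sigma<\sigma_c$, inequality \eqref{dim} contains Akutagawa's theorem. As $\sigma\to1$ the bound tends to $(n-2)/2$, the constant of Schoen and Yau \cite{SY} for conformally flat metrics of nonnegative scalar curvature. When $s(\sigma)$ is an integer $j\ge0$, equality holds for \eqref{tubes} with $\nu^2=(n-j-1)/(j+1)$.

Our main result is that dimension is essentially the only obstruction.

\begin{theorem}\label{thB}
A nonempty closed set $\Lambda\subset S^n$ is the asymptotic boundary of a complete spacelike hypersurface of constant mean curvature $\sigma\in[0,1)$, for some $\sigma$, if and only if it has at least two points and
\[ \dim_A\Lambda<\frac{n-2}2 . \]
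In that case there is $\sigma_0(\Lambda)<1$ such that, for $\sigma\in[0,1]$, problem \eqref{plateau} is solvable exactly when $\sigma\ge\sigma_0(\Lambda)$. Moreover
\begin{equation}\label{sigma0}
\sigma_0(\Lambda)\ge\frac2n\sqrt{(s+1)(n-1-s)},\qquad s=\dim_A\Lambda,
\end{equation}
with equality for round spheres.
\end{theorem}

Montiel \cite{Mo2} showed that a complete hypersurface with $H=\sigma_c$ and more than one end is a hyperbolic cylinder. Theorem \ref{thA} removes the hypothesis on the ends.

\begin{corollary}\label{cor}
A complete spacelike hypersurface in $dS_{n+1}$ of constant mean curvature $|H|\le\sigma_c$ is an umbilic sphere or a hyperbolic cylinder.
\end{corollary}

In particular $\sigma_0>\sigma_c$ for a set of three points, so $\sigma_0$ is not a function of the dimension alone. We do not know whether \eqref{dim} is optimal when $s(\sigma)$ is not an integer, and we obtain no necessary and sufficient condition for the single value $\sigma=1$.

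Our last result concerns maximal globally hyperbolic spatially compact (MGHC) spacetimes of constant curvature. Andersson, Barbot, B\'eguin and Zeghib \cite{ABBZ} proved that the flat and anti-de Sitter ones are globally foliated by Cauchy hypersurfaces of constant mean curvature. In the de Sitter case their general result is a foliation near the singularity. To our knowledge it has remained open whether a global foliation always exists.

\begin{theorem}\label{thC}
For every $n\ge3$ there is an MGHC de Sitter spacetime of dimension $n+1$ that has no smooth foliation by Cauchy hypersurfaces of constant mean curvature.
\end{theorem}

Here the constant may depend on the leaf in any way, and is not assumed to be monotone. The Cauchy hypersurfaces of our examples are connected sums of three copies of $S^1\times S^{n-1}$.

Several of our tools come from elsewhere. Embeddedness rests on the Liouville theorem of Schoen and Yau, applied to the metric induced by the null Gauss map. The use of this metric follows \cite{EGM,BEQ} in hyperbolic space. Mazzeo and Pacard \cite{MP} related constant mean curvature near a conformal infinity to the scalar curvature there. Recently Gaia, Mazzeo and Miranda \cite{GMM} used that relation, with Schottky groups, to construct stable hypersurfaces in hyperbolic space. The subharmonic function \eqref{sub} is the one in the asymptotic angle maximum principle of \cite{SX}.

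The paper is organized as follows. Section \ref{s2} collects formulas and proves convexity, and Section \ref{s3} shows that $\Sigma$ is a graph. Section \ref{s4} contains the estimates \eqref{height} and \eqref{dim}. In Section \ref{s5} we solve the Dirichlet problem above a subsolution, and in Section \ref{s6} we construct the subsolution and prove Theorem \ref{thB}. Theorem \ref{thC} is proved in Section \ref{s7}.

\section{Formulas on hypersurfaces}\label{s2}

Let $X:\Sigma\to dS_{n+1}$ be a spacelike immersion with $H=\sigma$, induced metric $g$ and future unit normal $N$. The shape operator is defined by $dN=dX\circ A$. We write $h_{ij}$ for the second fundamental form and $\kappa_i$ for its eigenvalues. Then $\nabla_{ij}X=-g_{ij}X+h_{ij}N$, and the principal planes have sectional curvature $1-\kappa_i\kappa_j$.

For a fixed vector $\xi\in\R^{n+1,1}$ put
\[ p=p_\xi=-\la X,\xi\ra,\qquad q=q_\xi=-\la N,\xi\ra . \]
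By the Codazzi equation,
\begin{equation}\label{pq}
\nabla q=A\nabla p,\qquad \Delta p=-np+n\sigma q,\qquad \Delta q=|A|^2q-n\sigma p .
\end{equation}
Splitting vectors along $T\Sigma$, $X$ and $N$ gives
\begin{equation}\label{split}
\la\xi,\eta\ra=\la\nabla p_\xi,\nabla p_\eta\ra+p_\xi p_\eta-q_\xi q_\eta .
\end{equation}
If $\xi$ is future null, then $q>0$ and $|\nabla p|^2=q^2-p^2$.

On a graph in the model \eqref{model} we have
\begin{equation}\label{pa}
p_a=\frac1u,\qquad q_a=\frac\nu u,\qquad p_{\xi(\zeta)}=\frac{|x-\zeta|^2-u^2}{2u}.
\end{equation}
The formula for $\Delta p_a$ is equation \eqref{eq}. From \eqref{pq} we also get
\begin{equation}\label{sub}
\Delta\frac{\nu-\sigma}{u}=(|A|^2-n\sigma^2)\frac\nu u\ge0 .
\end{equation}

We shall often use the touching principle: if $u\ge v$ near a point and $u=v$ at that point, then $Q[u]\le Q[v]$ there. The cone $u=\theta|x|$ has principal curvatures $\nu,\nu^{-1},\dots,\nu^{-1}$ and mean curvature
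\[ \mu(\theta)=\frac1n\Big(\nu+\frac{n-1}\nu\Big). \]
Let $\theta_c$ be the slope with $\nu^2=n-1$. The function $\mu$ decreases on $(0,\theta_c]$ and increases on $[\theta_c,1)$. Moreover $\mu(\theta_c)=\sigma_c$ and $\mu(\theta_n)>1$.

\begin{lemma}\label{convex}
If $\Sigma$ is complete and $0\le\sigma\le1$, then $0\le A\le n$.
\end{lemma}

\begin{proof}
Simons' identity, in a principal frame, reads
\[ (\Delta h)_{ii}=(|A|^2+n)\kappa_i-n\sigma(\kappa_i^2+1). \]
Let $f=\sum\min(\kappa_i,0)^4$. This is a convex $C^2$ function of $A$, and hence
\[ \Delta f\ge4\sum_{\kappa_i<0}\kappa_i^3(\Delta h)_{ii}\ge4|A|^2f\ge4f^{3/2}. \]
The function $F=(1+f)^{-1/4}$ therefore satisfies
\[ F\Delta F\le-\Big(\frac f{1+f}\Big)^{3/2}+5|\nabla F|^2 . \]
The Ricci eigenvalues $n-1-n\sigma\kappa_i+\kappa_i^2$ are bounded below, so the Omori--Yau maximum principle \cite{Y} applies at $\inf F$. It gives $\sup f=0$. Thus $A\ge0$, and $A\le n$ because $\operatorname{tr}A\le n$.
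\end{proof}

\section{The Gauss map and the half space model}\label{s3}

In this section $\Sigma$ is complete and $0\le\sigma\le1$. The vector $X+N$ is future null, and its ray defines the Gauss map $G:\Sigma\to S^n$.

\begin{lemma}\label{tilt}
If $\xi$ is future null and its ray is not in $G(\Sigma)$, then $0<q_\xi\le np_\xi$ on $\Sigma$.
\end{lemma}

\begin{proof}
By hypothesis $p+q=-\la X+N,\xi\ra>0$. Suppose that $np-q=-\beta<0$ at some point. Wherever $np-q\le-\beta$ we have
\[ q-p=\frac{(n-1)(p+q)-2(np-q)}{n+1}\ge\frac{2\beta}{n+1},\qquad
|\nabla p|^2\ge\frac{2\beta}{n+1}(p+q). \]
Follow the integral curve of $-\nabla p/|\nabla p|$ from the given point. Since $A\le n$, the function $np-q$ does not increase along it. By completeness the curve exists for all time. Since $A\ge0$, we have $(p+q)'\le-|\nabla p|$. Hence $\sqrt{p+q}$ decreases at a definite rate, which is impossible.
\end{proof}

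For the graph of an admissible solution, $p_a+q_a>0$ by \eqref{pa}, so $\infty\notin G(\Sigma)$. Lemma \ref{tilt} gives $\nu\le n$, that is,
\begin{equation}\label{univ}
|Du|\le\theta_n,\qquad u\le\theta_n\rho .
\end{equation}

We use the following theorem of Schoen and Yau \cite{SY}, in the final form due to Lesourd, Unger and Yau \cite{LUY} and Chodosh and Li \cite{CL}.

\begin{theorem}\label{liouville}
Let $M^n$, $n\ge3$, be a complete locally conformally flat manifold of nonnegative scalar curvature. Then every conformal immersion $M\to S^n$ is injective, and the boundary of its image has zero Newtonian capacity.
\end{theorem}

\begin{proposition}\label{graph}
Suppose that $\Sigma$ is noncompact. Then $\Lambda=S^n\setminus G(\Sigma)$ is a nonempty closed set of measure zero. If $\infty\in\Lambda$, then $\Sigma$ is the graph over $\Omega=G(\Sigma)$ of an admissible solution. In particular $\partial_\infty\Sigma=\Lambda$.
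\end{proposition}

\begin{proof}
The metric induced by $X+N$ is $\hat g=g((1+A)\cdot,(1+A)\cdot)\ge g$. It is complete, and $G:(\Sigma,\hat g)\to S^n$ is a conformal immersion. Since $1+A$ is a Codazzi tensor, the principal planes have $\hat g$-curvature
\[ \frac{1-\kappa_i\kappa_j}{(1+\kappa_i)(1+\kappa_j)}
=\frac12\Big(\frac{1-\kappa_i}{1+\kappa_i}+\frac{1-\kappa_j}{1+\kappa_j}\Big). \]
By Jensen's inequality the scalar curvature of $\hat g$ is at least $n(n-1)\frac{1-\sigma}{1+\sigma}\ge0$. Theorem \ref{liouville} shows that $G$ is a diffeomorphism onto its image, and so $\Lambda\neq\emptyset$. A closed set of capacity zero has measure zero and does not separate. Hence $\Lambda=\partial G(\Sigma)$, and $\Lambda$ has measure zero.

Let $\infty\in\Lambda$. By Lemma \ref{tilt}, $\Sigma$ lies in the steady state space. Write its points as $X(x,u)$. Then $x:\Sigma\to\R^n$ is a local diffeomorphism, and $|Du|\le\theta_n$ for the local graphs. For $\zeta\in E$ and $\xi=\xi(\zeta)$, formulas \eqref{split} and \eqref{pa} and Lemma \ref{tilt} give
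\[ 1=-\la\xi,a\ra\le2q_\xi q_a\le2n^2p_\xi p_a=n^2\,\frac{|x-\zeta|^2-u^2}{u^2}. \]
Thus $u\le\theta\rho(x)$ with $\theta=(1+n^{-2})^{-1/2}<1$. Also $\la X,X+N\ra>0$, which by \eqref{pa} means $|G-x|<u$. Consequently the segment from $x$ to $G$ lies in $\Omega$, and $\rho(G)\ge(1-\theta)\rho(x)$. (If $E$ is empty, the statements about $\rho$ are not needed.)

Let $\gamma:[0,1]\to\Omega$ be a $C^1$ path that has been lifted through $x$ over $[0,t)$. Along the lift $u$ is bounded, so $G$ stays in a compact subset of $\Omega$. The lift therefore stays in a compact subset of $\Sigma$, and it extends. This shows that $x:\Sigma\to\Omega$ is a covering. It is homotopic to the diffeomorphism $G$, so it is onto on fundamental groups and is itself a diffeomorphism. The function $u$ extends by zero to $E$ and is admissible.
\end{proof}

\section{Height estimates and the dimension of the asymptotic boundary}\label{s4}

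The dimension estimate needs only an upper bound for the mean curvature.

\begin{proposition}\label{dimprop}
Let $0\le\sigma<1$, and let $u$ be admissible with $Q[u]\le\sigma$. Then $s(\sigma)\ge0$ and $\dim_AE\le s(\sigma)$.
\end{proposition}

\begin{proof}
Choose $s$ with $s(\sigma)<s<n-2-s(\sigma)$ and put $\alpha=n-1-s$. Then $0<\alpha<n$ and $4\alpha(n-\alpha)>n^2\sigma^2$. Since $\nu$ is bounded, there is $c>0$ with
\begin{equation}\label{poly}
n(\nu-\sigma)-\alpha\nu|Du|^2=\frac{(n-\alpha)\nu^2-n\sigma\nu+\alpha}{\nu}\ge c .
\end{equation}

Let $B_R$ be any ball in $\R^n$. Take a cutoff $\eta\ge0$ supported in $B_{2R}$, with $\eta=1$ on $B_R$ and $|D\eta|\le C/R$. Let $\chi\ge0$ be a smooth nondecreasing function that vanishes on $[0,\e]$ and equals one on $[2\e,\infty)$. Multiply the inequality
\[ \dv(\nu Du)\ge\frac nu(\nu-\sigma) \]
by $\eta^{\alpha+1}u^{-\alpha}\chi(u)$, which has compact support in $\Omega$, and integrate by parts. The term containing $\chi'$ has the favorable sign. By \eqref{poly} and H\"older's inequality,
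\[ c\int\chi\Big(\frac\eta u\Big)^{\alpha+1}\le\frac CR\int\chi\Big(\frac\eta u\Big)^{\alpha}
\le CR^{\frac n{\alpha+1}-1}\Big(\int\chi\Big(\frac\eta u\Big)^{\alpha+1}\Big)^{\frac\alpha{\alpha+1}} . \]
Letting $\e\to0$ we obtain
\begin{equation}\label{aikawa}
\int_{B_R}u^{s-n}\,dx\le CR^s ,
\end{equation}
with $C$ independent of the ball.

If $s(\sigma)<0$ we could take $s<0$, and $R\to\infty$ would give a contradiction. Now let $\zeta_1,\dots,\zeta_m$ be a maximal $r$-separated subset of $E\cap B_R$, where $r<R$. The balls $B(\zeta_i,r/2)$ are disjoint, and $u\le r$ on each of them. As $E$ has measure zero, \eqref{aikawa} on $B_{2R}$ gives $mr^s\le CR^s$. Thus $\dim_AE\le s$, and we let $s$ decrease to $s(\sigma)$.
\end{proof}

Inequality \eqref{aikawa} implies Aikawa's integrability condition for $\rho$, whose relation to the Assouad dimension is the subject of \cite{LT}.

\begin{lemma}\label{lower}
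For every $\ol\sigma<1$ there is $c=c(n,\ol\sigma)>0$ with the following property. If $u$ is an admissible solution with $0\le\sigma\le\ol\sigma$, and $\ol B(x_0,R)\subset\Omega$, then $u(x_0)\ge cR$.
\end{lemma}

\begin{proof}
Put $z=(\nu-\sigma)/u\ge(1-\ol\sigma)/u$. It suffices to bound $Rz(x_0)$. Suppose that $R_iz_i(x_i)\to\infty$ for a sequence of solutions $u_i$ and balls. Let $x_i'$ maximize $(R_i-|x-x_i|)z_i(x)$ on the $i$-th ball, put $\lambda_i=z_i(x_i')$, and consider the solutions
\[ \lambda_i\,u_i(x_i'+x/\lambda_i). \]
Their domains exhaust $\R^n$. For them $z(0)=1$, and $z\le1+o(1)$ on compact sets. By \eqref{univ} they have uniformly bounded $\nu$. They are locally bounded above, and bounded below by $(1-\ol\sigma)/2$ on compact sets.

By the interior estimates for quasilinear equations \cite{GT}, a subsequence converges smoothly to a solution on $\R^n$ with $\nu\le n$ and $z\le z(0)=1$. By \eqref{sub} and the strong maximum principle, $z\equiv1$. Equation \eqref{eq} becomes $\dv(\nu Du)=n$. This is impossible on all of $\R^n$ for the bounded vector field $\nu Du$.
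\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
The first assertions are Proposition \ref{graph}. Let $\sigma<1$. If $E$ were empty, we could let $R\to\infty$ in Lemma \ref{lower}. So $\Lambda$ has at least two points. Estimate \eqref{height} follows from Lemma \ref{lower} and \eqref{univ}, and \eqref{dim} from Proposition \ref{dimprop}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The compact case is \cite{Mo1}. Otherwise Theorem \ref{thA} gives $|H|=\sigma_c$ and $\dim_A\Lambda=0$. Thus $\Lambda$ is totally disconnected and has at least two points, so $\Sigma\cong S^n\setminus\Lambda$ has more than one end. Now apply \cite{Mo2}.
\end{proof}

We record a consequence of \eqref{univ}, Lemma \ref{lower} and the interior estimates.

\begin{corollary}\label{compact}
Admissible solutions with $0\le\sigma\le\ol\sigma<1$ satisfy
\[ \rho/C\le u\le\theta_n\rho,\qquad |D^ku|\le C_k\rho^{1-k}, \]
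with constants depending only on $n$, $k$ and $\ol\sigma$. For fixed $E$ they form a compact set in $C^\infty_{\rm loc}(\Omega)$.
\end{corollary}

\section{Gradient estimates and the Dirichlet problem}\label{s5}

The comparison principle fails for \eqref{eq} when $\sigma<1$, so we use monotone iteration. We start from a theorem of Bartnik and Simon \cite{BS}. Let $U$ be a smooth bounded domain and let $\varphi\in C^\infty(\ol U)$ have $|D\varphi|<1$ on $\ol U$. Then the maximal surface equation $\dv(\nu Du)=0$ has a solution in $C^\infty(\ol U)$ with $u=\varphi$ on $\partial U$ and $|Du|<1$ on $\ol U$.

\begin{lemma}\label{dirichlet}
Let $U$ be a smooth bounded domain and $0\le\sigma\le1$. Suppose that $\ul u\in C^\infty(\ol U)$ satisfies $\ul u>0$, $|D\ul u|<1$ and $Q[\ul u]\le\sigma$ on $\ol U$. Then \eqref{eq} has a solution $u\in C^\infty(\ol U)$ with $u\ge\ul u$ and $|Du|<1$ on $\ol U$, and $u=\ul u$ on $\partial U$.
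\end{lemma}

\begin{proof}
For $\beta\in C^\infty(\ol U)$ with $0\le\beta\le n/\ul u$, consider
\begin{equation}\label{aux}
\dv(\nu Du)=\beta(x)(\nu-\sigma)\ \text{ in }U,\qquad u=\ul u\ \text{ on }\partial U .
\end{equation}
This equation does not contain $u$ itself, so it obeys the comparison principle. Since $\nu\ge\sigma$, the function $\ul u$ is a subsolution, and the maximal graph $\ol u$ with the same boundary values is a supersolution. Hence $\ul u\le u\le\ol u$, and on $\partial U$
\[ |Du|\le\max(|D\ul u|,|D\ol u|)<1 . \]

We next bound $\nu$ inside $U$, in the manner of \cite{Ba}. Regard the graph as a hypersurface of Minkowski space $\R^{n,1}$, and mark its geometric quantities with a tilde. Then $\tilde H=\operatorname{tr}\tilde A=\beta(\nu-\sigma)\ge0$, and
\[ |\tilde\nabla u|^2=\nu^2-1,\quad \tilde\Delta u=\tilde H\nu,\quad \tilde\nabla\nu=\tilde A\tilde\nabla u,\quad
\tilde\Delta\nu=|\tilde A|^2\nu+\la\tilde\nabla\tilde H,\tilde\nabla u\ra . \]
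Let $\beta,|D\beta|\le C_0$. Suppose that $\log\nu+Ku$, with $K>0$, has an interior maximum at which $Du\neq0$. There $\tilde\nabla\nu=-K\nu\tilde\nabla u$, so $-K\nu$ is an eigenvalue of $\tilde A$. Since $\tilde H\ge0$, it follows that $|\tilde A|^2\ge\frac n{n-1}K^2\nu^2$. Also $\la\tilde\nabla\beta,\tilde\nabla u\ra=\nu^2D\beta\cdot Du$, and so
\[ \la\tilde\nabla\tilde H,\tilde\nabla u\ra\ge-C_0(1+K)\nu^3 . \]
Therefore
\[ 0\ge\tilde\Delta(\log\nu+Ku)\ge\Big(\frac{K^2}{n-1}-C_0(1+K)\Big)\nu^2 , \]
which is false for large $K=K(n,C_0)$. Thus $\nu$ is bounded on $\ol U$.

The equation is now uniformly elliptic. The global $C^{1,\alpha}$ and Schauder estimates \cite{GT} bound $u$ in $C^{2,\alpha}(\ol U)$ in terms of $U$, $\ul u$ and $C_0$. The linearized operator has no zero order term. The continuity method with $t\beta$, $0\le t\le1$, starting from $\ol u$, therefore solves \eqref{aux}.

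Put $u_0=\ul u$, and let $u_{k+1}$ solve \eqref{aux} with $\beta=n/u_k$. By induction $u_k$ is a subsolution of that problem, so $u_{k+1}\ge u_k$. Since $u_k\ge\ul u$ and $|Du_k|<1$, the constant $C_0$ is independent of $k$. The sequence converges to the required solution.
\end{proof}

To exhaust $\Omega$ we need an interior estimate, which we obtain by the method of Cheng and Yau \cite{CY}.

\begin{proposition}\label{exist}
Let $E\ne\emptyset$ and $0\le\sigma\le1$. If there is an admissible $\ul u\le\theta_n\rho$ with $Q[\ul u]\le\sigma$, then \eqref{eq} has an admissible solution $u\ge\ul u$.
\end{proposition}

\begin{proof}
Exhaust $\Omega$ by smooth domains $U_j\Subset\Omega$, and let $u=u_j$ be given by Lemma \ref{dirichlet}.

First, $u\le\theta_n\rho$. Otherwise, for some $\zeta\in E$, the function $u/|x-\zeta|$ has an interior maximum $\theta>\theta_n$. At that point $\theta=|Du|<1$, and the touching principle gives $\sigma\ge\mu(\theta)>1$, a contradiction.

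Next fix $x_0\in\Omega$, and put $u_*=u(x_0)/2$ and $r=|x-x_0|$. Consider
\[ Z=\{x\in\ol U_j:u(x)\ge u_*+r\}. \]
On $Z$ we have $r\le\theta_n(\rho(x_0)+r)$ and $\rho\ge\ul u(x_0)/2$. So $Z$ lies in a compact subset of $\Omega$ that does not depend on $j$, and $Z\subset U_j$ for large $j$. Since $|Du|<1$, the function $u-r$ increases as a point of $Z$ moves straight toward $x_0$. Hence $Z$ is starshaped and $u-r\le2u_*$ on $Z$.

Apply Section \ref{s2} with the unit vector $\xi=X(x_0,u_*)$, and put
\[ \ell=-p_\xi=1+\frac{(u-u_*)^2-r^2}{2uu_*},\qquad q=q_\xi . \]
Then $1\le\ell\le2$ on $Z$ and $\ell=1$ on $\partial Z$. At $x_0$ we have $\ell=5/4$ and $q=3\nu/4$. By \eqref{pq} and \eqref{split},
\[ \nabla q=-A\nabla\ell,\quad \Delta\ell=-n\ell-n\sigma q,\quad \Delta q=|A|^2q+n\sigma\ell,\quad |\nabla\ell|^2=q^2+1-\ell^2 . \]

Consider the maximum of $q(\ell-1)^K$ on $Z$, where $K=2n$. It is positive and is attained at an interior point. Suppose $q\ge2$ there. Then $0<|\nabla\ell|\le q$, and $\nabla\ell$ is an eigenvector of $A$ with eigenvalue $\kappa=Kq/(\ell-1)\ge q$. Taking the Laplacian of the logarithm,
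\[ 0\ge|A|^2-\kappa^2-\frac{\kappa^2}K-\frac{Kn\ell}{\ell-1}-n\sigma\kappa
\ge\frac{(\kappa-n\sigma)^2}{n-1}-\frac{\kappa^2}{2n}-2n\kappa . \]
So $q\le\kappa\le C(n)$ at the maximum point. In either case $q(\ell-1)^K\le C(n)$ on $Z$, and therefore $\nu(x_0)\le C(n)$.

This holds for large $j$, uniformly for $x_0$ in compact subsets of $\Omega$. By the interior estimates a subsequence of $u_j$ converges to a solution with $\ul u\le u\le\theta_n\rho$ and $\nu\le C(n)$. This solution is admissible.
\end{proof}

\section{Completion of the proof of Theorem \ref{thB}}\label{s6}

The subsolution comes from a conformal metric $\phi^{-2}|dx|^2$ on $\Omega$ with bounded geometry and uniformly positive scalar curvature.

\begin{lemma}\label{subsol}
Let $E\ne\emptyset$ be a closed set satisfying \eqref{assouad} with constant $C_1$ and exponent $s<(n-2)/2$. Then there is an admissible $\ul u\le\theta_n\rho$ with $Q[\ul u]\le\sigma_*$, where $\sigma_*\in(0,1)$ depends only on $n$, $C_1$ and $s$.
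\end{lemma}

\begin{proof}
The set $E$ has measure zero, and $\Omega$ is connected because $s<n-1$. All constants below depend only on $n$, $C_1$ and $s$.

Let $x\in\Omega$ and $R\ge\rho(x)/2$. On $B(x,R)$ we have $\rho\le3R$. For $r\le4R$, the set $B(x,R)\cap\{\rho<r\}$ has volume at most $C(R/r)^sr^n$. Summing over dyadic values of $r$ and using $s<(n-2)/2$, we find
\begin{equation}\label{int}
\int_{B(x,R)}\rho^{-\frac{n+2}2}\le CR^{\frac{n-2}2}.
\end{equation}

Let $\tilde\rho\in C^\infty(\Omega)$ be the regularized distance \cite[Ch.~VI]{St}. It is comparable to $\rho$, and $|D^k\tilde\rho|\le C_k\rho^{1-k}$. Define
\[ v(x)=\int_\Omega|x-y|^{2-n}\,\tilde\rho(y)^{-\frac{n+2}2}\,dy . \]
The ball $B(x,\rho(x)/2)$ contributes an amount comparable to $\rho(x)^{-(n-2)/2}$. By \eqref{int}, the annulus at distance $2^k\rho(x)$ contributes at most $C(2^k\rho(x))^{-(n-2)/2}$. So $v$ is comparable to $\rho^{-(n-2)/2}$. Moreover $-\Delta v$ is a positive constant times $\tilde\rho^{-(n+2)/2}$, where $\Delta$ is now the Euclidean Laplacian. Interior estimates give $|D^kv|\le C_k\rho^{-k}v$.

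Put $\phi=v^{-2/(n-2)}$. Then $\phi$ is comparable to $\rho$, and $|D\phi|+\phi|D^2\phi|\le C$. Also
\[ \phi\Delta\phi-\frac n2|D\phi|^2=-\frac2{n-2}\,\phi^{\frac{n+2}2}\Delta v\ge c>0 . \]
Consequently, uniformly in $\Omega$,
\[ Q[\e\phi]=1-\frac{\e^2}n\Big(\phi\Delta\phi-\frac n2|D\phi|^2\Big)+O(\e^4)\le1-\frac{c\,\e^2}{2n} \]
for small $\e$. Take $\ul u=\e\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
Necessity follows from Theorem \ref{thA}, since $s(\sigma)<(n-2)/2$ for $\sigma<1$.

For sufficiency, place a point of $\Lambda$ at $\infty$. By Theorem \ref{thA}, the solutions of \eqref{plateau} with $\sigma\in[0,1]$ are exactly the graphs of admissible solutions of \eqref{eq}. Let $I\subset[0,1]$ be the set of $\sigma$ for which one exists. Lemma \ref{subsol} and Proposition \ref{exist} show that $I$ contains a number less than one. By \eqref{univ}, a solution for $\sigma$ can serve as $\ul u$ for every $\sigma'\in[\sigma,1]$. By Corollary \ref{compact}, $I$ contains its infimum. Hence $I=[\sigma_0,1]$ with $\sigma_0<1$.

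Inequality \eqref{sigma0} is \eqref{dim} solved for $\sigma$. The examples \eqref{tubes} give equality for round spheres.
\end{proof}

\section{The linearized operator and foliations of de Sitter spacetimes}\label{s7}

A function $\psi$ solves the linearization of \eqref{eq} at a solution $u$ exactly when $\varphi=\nu\psi/u$ is a Jacobi field on the graph, that is,
\[ \Delta\varphi=(|A|^2-n)\varphi . \]
By the Harnack inequality, a smooth limit of solutions that carry positive Jacobi fields carries one as well. For $\sigma_c<\sigma<1$, let $\Theta(\sigma)>\theta_c$ be the larger root of $\mu(\theta)=\sigma$. It is strictly increasing in $\sigma$.

\begin{lemma}\label{cone}
Let $u$ be an admissible solution for $E=\{0\}$, with $\sigma_c<\sigma<1$. Suppose that either
\begin{enumerate}
\item[(i)] $u\ge\theta_c|x|$, or
\item[(ii)] the graph of $u$ carries a positive Jacobi field.
\end{enumerate}
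Then $u=\Theta(\sigma)|x|$.
\end{lemma}

\begin{proof}
(i) Let $\theta_-$ and $\theta_+$ be the infimum and supremum of $u/|x|$. By Corollary \ref{compact}, each is attained for a limit of the dilates $u(rx)/r$. The touching principle gives $\mu(\theta_+)\le\sigma\le\mu(\theta_-)$. Since $\mu$ is increasing on $[\theta_c,1)$, we get $\theta_-=\theta_+=\Theta(\sigma)$.

(ii) We use an argument from \cite{BCN}. By Corollary \ref{compact} the graph is bi-Lipschitz to $\R\times S^{n-1}$. So there are compactly supported cutoffs $\eta_i\to1$ with $\int|\nabla\eta_i|^2\to0$. Let $\varphi$ be a positive Jacobi field and $J$ a bounded one. Then $\dv_g(\varphi^2\nabla(J/\varphi))=0$, and testing with $\eta_i^2J/\varphi$ gives
\[ \int\eta_i^2\varphi^2|\nabla(J/\varphi)|^2\le4\int J^2|\nabla\eta_i|^2\to0 . \]
Hence $J$ is a constant multiple of $\varphi$.

Rotations and dilations are isometries. They produce the bounded Jacobi fields
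\[ \frac\nu u\,(x_iu_j-x_ju_i),\qquad \frac\nu u\,(u-x\cdot Du). \]
Those of the first kind have zeros, so they vanish and $u$ is radial. The second vanishes identically or nowhere, so $u/|x|$ is monotone in $|x|$.

The dilates of $u$ therefore converge, at $0$ and at $\infty$, to cones of mean curvature $\sigma$ that carry positive Jacobi fields. On a cone,
\[ |A|^2-n=\nu^{-2}(\nu^2-1)(\nu^2-n+1), \]
which is negative when the slope is less than $\theta_c$. A cylinder has no positive strictly superharmonic function. So both cones have slope $\Theta(\sigma)$, and $u/|x|$ is constant.
\end{proof}

We now describe the spacetimes. Let $\gamma_3(x)=\lambda x$ with $\lambda>1$. Let $\gamma_1,\gamma_2$ be orientation preserving M\"obius maps that pair four disjoint closed balls in the annulus $\lambda^{-1/2}<|x|<\lambda^{1/2}$, so that the three maps generate a Schottky group. Its limit set $\Lambda$ is Ahlfors regular \cite{Su}. We take $\lambda$ large and the balls small, so that $\dim_A\Lambda<(n-2)/2$.

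Let $\Lambda'$ be the limit set of $\la\gamma_1,\gamma_2\ra$, which has positive dimension. Let $\Lambda_k$ be the limit set of the Schottky group
\[ \Gamma_k=\la\gamma_1,\gamma_2,\gamma_3^k\ra , \]
and define $E_k$, $\Omega_k$, $\rho_k$ accordingly. Then
\begin{equation}\label{sets}
\Lambda'\cup\{0,\infty\}\subset\Lambda_k\subset\Lambda,\qquad
\Lambda_k\cap\{\lambda^{1/2}<|x|<\lambda^{k-1/2}\}=\emptyset .
\end{equation}
The group $\Gamma_k$ acts by isometries on
\[ D_k=\{X:\la X,\xi\ra<0\text{ for all }\xi\in\Lambda_k\}=\{(x,u):0<u<\rho_k(x)\}. \]
The quotient $M_k=D_k/\Gamma_k$ is the MGHC de Sitter spacetime associated with the conformally flat manifold $\Omega_k/\Gamma_k$; see \cite{Sc,ABBZ}.

\begin{proof}[Proof of Theorem \ref{thC}]
We show that $M_k$ has no such foliation when $k$ is large. Suppose on the contrary that it has one for infinitely many $k$.

The vertical segments of $D_k$ are inextendible timelike curves. So the leaves lift to graphs $u_t$ over $\Omega_k$, with $t\in\R$ and $\partial_tu_t<0$, which fill $D_k$. On each graph the function $\max_{\xi\in\Lambda_k}q_\xi/p_\xi$ is continuous and $\Gamma_k$-invariant, hence bounded. Taking $\xi=a$ shows that $\nu$ is bounded, so $u_t$ is admissible. Write $H_k(t)=Q[u_t]$.

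\emph{Step 1: the least mean curvature.} Proposition \ref{dimprop} and $\Lambda'\subset\Lambda_k$ give $H_k(t)\ge\sigma_1$ for some $\sigma_1>\sigma_c$ independent of $k$ and $t$.

The sets $E_k\subset\Lambda$ satisfy \eqref{assouad} uniformly. By Lemma \ref{subsol} and Proposition \ref{exist}, there is $\sigma_2<1$, independent of $k$, for which the set $\mathcal S_k$ of admissible solutions on $\Omega_k$ with $\sigma=\sigma_2$ is nonempty. It is compact by Corollary \ref{compact}. By Theorem \ref{thA}, $\Gamma_k$ permutes the corresponding graphs.

We claim that the $\Gamma_k$-invariant function $t$ on $D_k$ attains its infimum on the union of these graphs. Indeed, using $\Gamma_k$ we can move a minimizing sequence so that its Gauss images lie in a compact subset of $\Omega_k$. Since $|G-x|<\theta_n\rho_k(x)$, the points $x$ then lie in a compact subset as well, and the claim follows from the compactness of $\mathcal S_k$. At the minimum some $v\in\mathcal S_k$ touches a leaf $u_t\ge v$. Hence $H_k(t)\le\sigma_2$ for that leaf.

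Fix $\sigma_3\in(\sigma_2,1)$. By Corollary \ref{compact}, the set $\{t:H_k(t)\le\sigma_3\}$ is bounded. So $H_k$ attains its minimum, at a time $\tau_k$. Passing to a subsequence,
\[ H_k(\tau_k)\to\sigma\in[\sigma_1,\sigma_2]. \]
Since $H_k'(\tau_k)=0$, the function $-\partial_tu_t$ gives a positive Jacobi field on the leaf $t=\tau_k$.

\emph{Step 2: limits along the neck.} Let
\[ N_k=\{\lambda^{k/3}\le|x|\le\lambda^{2k/3}\}. \]
Take radii $r_k\in[\lambda^{k/3},\lambda^{2k/3}]$ and times $t_k$ with $H_k(t_k)\le\sigma_3$. By \eqref{sets} and Corollary \ref{compact}, a subsequence of $u_{t_k}(r_kx)/r_k$ converges smoothly on compact subsets of $\R^n\setminus\{0\}$ to an admissible solution for $E=\{0\}$. We call this a \emph{neck limit}.

For $t_k=\tau_k$, every neck limit is $\Theta(\sigma)|x|$, by Lemma \ref{cone}(ii). Thus
\begin{equation}\label{top}
u_{\tau_k}/|x|\to\Theta(\sigma)>\theta_c\qquad\text{uniformly on }N_k .
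\end{equation}

\emph{Step 3: the mean curvature stays almost constant.} For large $k$, let $\tau_k'>\tau_k$ be the first time at which
\[ H_k(t)=\sigma_3\qquad\text{or}\qquad\min_{N_k}u_t/|x|=\theta_c . \]
It exists because $u_t\to0$ as $t\to\infty$. Take any $t_k\in[\tau_k,\tau_k']$ and $r_k=\lambda^{k/2}$. A neck limit $u$ has mean curvature $\sigma'\ge\sigma$, and by \eqref{top} it satisfies
\[ \theta_c|x|\le u\le\Theta(\sigma)|x| . \]
Lemma \ref{cone}(i) gives $u=\Theta(\sigma')|x|$, and so $\sigma'=\sigma$. Therefore
\begin{equation}\label{flat}
\sup_{\tau_k\le t\le\tau_k'}|H_k(t)-\sigma|\to0 .
\end{equation}
In particular, for large $k$ it is the second alternative that defines $\tau_k'$. So $u_{\tau_k'}(x_k)=\theta_c|x_k|$ for some $x_k\in N_k$.

\emph{Step 4: the contradiction.} Put $r_k=|x_k|$ and assume $x_k/r_k\to e$. Let $j$ be so large that $\theta_c+1/j<\Theta(\sigma)$. By \eqref{top}, for large $k$ there is $t_k^j\in[\tau_k,\tau_k']$ with
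\[ u_{t_k^j}(x_k)=(\theta_c+1/j)\,r_k . \]
Along a diagonal subsequence, let $u$ and $u^j$ be the neck limits for the times $\tau_k'$ and $t_k^j$. By \eqref{flat} they all have mean curvature $\sigma$. Moreover
\[ u^j\ge u,\qquad u(e)=\theta_c,\qquad u^j(e)-u(e)=1/j . \]

The differences $u^j-u$ solve linear elliptic equations whose ellipticity and coefficients are controlled on compact sets, uniformly in $j$. By the Harnack inequality and the Schauder estimates, $u^j\to u$, and a subsequence of $j(u^j-u)$ converges to a positive solution of the linearized equation at $u$. Lemma \ref{cone}(ii) now gives $u(e)=\Theta(\sigma)>\theta_c$. This contradiction completes the proof.
\end{proof}

\end{document}
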